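\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dom}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
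\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Cubic Schr\"odinger Equation between Two Heat Baths]{Global Well-Posedness and Exponential Mixing\\ for the Cubic Schr\"odinger Equation\\ between Two Heat Baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on an interval whose endpoints are coupled to two Langevin reservoirs through stochastic boundary conditions. The evolution is Hamiltonian in the interior and there is no ultraviolet cutoff. For arbitrary temperatures, chemical potentials and friction coefficients, we prove global well-posedness in $H^s$ for $s$ slightly below $1/2$, and exponential convergence to a unique steady state. When the two reservoirs agree, this state is the grand canonical Gibbs measure.
\end{abstract}

\maketitle
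\tableofcontents

\section{Introduction}

A Hamiltonian system placed between two reservoirs at different temperatures is expected to settle into a unique nonequilibrium steady state. Since there is no formula for this state, its existence is the first problem in the mathematical theory of heat conduction \cite{BLR}. For a class of finite anharmonic chains it was solved by Eckmann, Pillet and Rey-Bellet \cite{EPR}, and exponential convergence was obtained in \cite{RT02}. Much less is known for nonlinear fields, whose thermal configurations have infinite energy. Rey-Bellet and Thomas \cite{RT05} constructed the dynamics of a nonlinear wave equation coupled to reservoirs and proved invariance of the Gibbs measure at equal temperatures. At different temperatures, steady states of that model have been studied with an ultraviolet cutoff \cite{WT} and in perturbation theory \cite{GT}.

For the nonlinear Schr\"odinger equation, the equilibrium theory goes back to Lebowitz, Rose and Speer \cite{LRS}. Relaxation to equilibrium under a single bath acting in the bulk is studied in \cite{LMW,CFL}. With two different baths, we know of numerical studies of the lattice equation, such as \cite{ILLP}, and of the theorem of Hani, Li, Nahmod and Staffilani \cite{HLNS} on a three-mode reduction. We are not aware of a construction of a steady state for the full equation between two heat baths. We give one here.

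Let $\Dom=(0,\pi)$ and $\Gamma=\{0,\pi\}$, and let $\partial_n$ be the outward derivative. The complex field $u$ solves
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
i\partial_tu&=-\partial_x^2u+u+|u|^2u,&&\text{on }\R_+\times\Dom,\\
\gamma_j(\partial_t+i\mu_j)u+\partial_nu&=\sqrt{2\gamma_j\mathsf T_j}\,\dot W_j,&&\text{on }\R_+\times\{j\},\ j\in\Gamma .
\end{aligned}\right.
\end{equation}
The real and imaginary parts of $W_0,W_\pi$ are four independent standard Brownian motions. The first equation is Hamiltonian, with energy
\[
\HH(u)=\tfrac12\|u\|_{H^1}^2+\tfrac14\|u\|_{L^4}^4 .
\]
The derivative of $\HH$ with respect to the boundary value $u(j)$ is $\partial_nu(j)$. The second equation is therefore a Langevin equation for $u(j)$, with friction $\gamma_j$, temperature $\mathsf T_j$ and chemical potential $\mu_j$. It is a continuum counterpart of the thermostats attached to the end sites of the lattice in \cite{ILLP}.

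\subsection{Main Results}

\begin{hypothesis}\label{hyp}
For $j\in\Gamma$ we have $\gamma_j>0$, $\mathsf T_j>0$ and $\mu_j\in\R$. The regularity exponent is $s=(1-\delta)/2$, where $0<\delta\le10^{-3}$.
\end{hypothesis}

\begin{remark}
Typical fields under the Gibbs measure belong to $H^s$ exactly when $s<1/2$, which explains the choice of $s$. Any other length of the interval, and any positive coefficient of the cubic term, reduce to \eqref{eq:main} by scaling. The coefficient of the linear term is then adjusted by the substitution $u\mapsto e^{imt}u$, which shifts the $\mu_j$.
\end{remark}

Functions in $H^s$ have no traces, so we include the boundary values in the state $U=(u,b)$. Set $X^\alpha=H^\alpha(\Dom)\times\C^\Gamma$ and $X=X^0$, with the real inner product
\[
\langle U,U'\rangle=\Re\int_\Dom u\overline{u'}\,\dd x+\Re\sum_{j}b_j\overline{b_j'} .
\]
A field $v\in H^1$ is identified with $(v,v|_\Gamma)\in X$. A force acting in the bulk, such as $g(u):=|u|^2u$, is identified with $(g(u),0)$. Put $\sigma_j=\sqrt{2\gamma_j\mathsf T_j}$ and
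\[
JU=\big(iu,(-\gamma_jb_j)_j\big),\qquad Kv=(-v''+v,\partial_nv)\quad(v\in H^2).
\]

\begin{definition}\label{def:sol}
A solution of \eqref{eq:main} with initial state $U_0\in X^s$ is an adapted process $U=(u,b)$ with continuous paths in $X^s$ such that, almost surely, for all $\varphi\in H^2$ and $t\ge0$,
\begin{equation}\label{eq:weak}
\langle JU(t)-JU_0,\varphi\rangle=\int_0^t\big(\langle U,K\varphi\rangle+\langle g(u),\varphi\rangle\big)\dd r-\sum_j\Re\big(\xi_j(t)\overline{\varphi(j)}\big),
\end{equation}
where $\xi_j(t)=\sigma_jW_j(t)-i\gamma_j\mu_j\int_0^tb_j\,\dd r$.
\end{definition}

\begin{theorem}[Global well-posedness]\label{thm:gwp}
Under Hypothesis \ref{hyp}, problem \eqref{eq:main} has a unique global solution for every $U_0\in X^s$. The solutions define a Markov semigroup $(\PP_t)_{t\ge0}$ on $X^s$.
\end{theorem}

\begin{theorem}[The steady state]\label{thm:mix}
Under Hypothesis \ref{hyp}, the semigroup $(\PP_t)$ has exactly one invariant probability measure $\nu$ on $X^s$. It has the following properties.
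\begin{enumerate}
\item $\int\exp(\|U\|_{X^s}^{4/3})\,\nu(\dd U)<\infty$.
\item There is $c>0$, and for every $R$ there is $C_R$, such that
\[
\Big|\PP_tf(U_0)-\int f\,\dd\nu\Big|\le C_Re^{-ct}\qquad(t\ge0,\ \|U_0\|_{X^s}\le R)
\]
for all $1$-Lipschitz functions $f:X\to[-1,1]$.
\item If $\mathsf T_0=\mathsf T_\pi=\mathsf T$ and $\mu_0=\mu_\pi=\mu$, then $\nu$ is the Gibbs measure of $\HH(u)-\frac\mu2\|u\|_{L^2}^2$ at temperature $\mathsf T$, defined in Appendix \ref{app:gibbs}.
\end{enumerate}
\end{theorem}

Neither the temperatures nor the differences between the reservoirs are assumed small. The proof does not use the integrability of the cubic equation. It gives no explicit value for the rate $c$.

\begin{remark}[Comparison with the literature]\
\begin{enumerate}
\item In \cite{HLNS}, a unique steady state and polynomial convergence are obtained for three resonant Fourier modes when one temperature is large. The baths there are separated in frequency and ours are separated in space. Theorem \ref{thm:mix} therefore does not address the cascade questions raised in that paper.
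\item Mixing for Schr\"odinger equations with white-in-time noise is proved in \cite{DO,LLS} at polynomial rates, with damping everywhere and noise that is smooth in space. The exponential rates of \cite{CXZZ,CXZ} concern bounded noise. In these works the solutions have finite energy, and the energy provides the a priori bounds. In \eqref{eq:main}, noise and friction act at two points, and the fluctuation--dissipation relation forces us below $H^{1/2}$.
\item White noise boundary conditions go back to \cite{DZ} in the parabolic setting. Without noise and with $\mu_j=0$, our boundary condition is the stabilizing feedback of Machtyngier and Zuazua \cite{MZ}. It was studied for nonlinear equations, at $H^1$ regularity and above, in \cite{CCLL}.
\end{enumerate}
\end{remark}

The main difficulty is to find a Lyapunov function. The baths feed the frequencies below $N$ with energy at a rate of order $N$, while a field of energy $E$ loses energy at a rate of order $E$. To see any decay we must truncate at some $N\ll E$, and then show that the nonlinear flux across frequency $N$ is $o(E)$ per unit time. This is an almost conservation law in the sense of the $I$-method \cite{CKSTT}; see \cite{CLO} for a stochastic version.

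We regularize by a causal filter in time instead of a multiplier in space. The filter commutes with the boundary conditions. Its commutator with the nonlinearity is quadratic in the high frequency part, as in \cite{CET}. (Time derivatives are also used to build modified energies, above $H^1$, in \cite{PTV}.) For $N\sim E$, the Strichartz estimate bounds the resulting flux by $O(E)$, which is just insufficient. We gain a small power of $E$ from local smoothing, since fast waves spend little time near the peaks of the slow part of the field.

For mixing we follow the ``stable--compact'' strategy of Liu and Lu \cite{LL} and Liu, Lu and Shi \cite{LLS}; see also \cite{Sh,CXZ}. The derivative of the flow is a contraction up to a compact operator, and the compact part is cancelled by a finite-dimensional shift of the noise. We verify the ingredients for \eqref{eq:main} and include the coupling argument.

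Section \ref{sec:prel} collects the linear estimates. Section \ref{sec:wp} contains the a priori bound and the proof of Theorem \ref{thm:gwp}. Parts (1) and (2) of Theorem \ref{thm:mix} are proved in Section \ref{sec:mix}. The reduction of the linear operator to the Dirichlet one and the proof of part (3) are in the appendices.

\subsubsection{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\Dom)$. Mixed norms $L^q_tL^p_x$ are taken over the time interval under consideration. The vector $\one_j\in X$ has bulk component $0$ and boundary component $(\delta_{jk})_{k\in\Gamma}$. The operator $K_D$ is $-\partial_x^2+1$ with Dirichlet conditions, so the domain of $K_D^{\alpha/2}$ is $H^\alpha$ for $0\le\alpha<1/2$. The projection $\Pi_{\le D}$ keeps the modes $\sin kx$ with $k\le D$, and $\Pi_{>D}=\Id-\Pi_{\le D}$. These projections are bounded from $H^1$ to $L^\infty$ uniformly in $D$, because the partial sums of $\sum k^{-1}\sin kx$ are bounded. Finally, $\omega_N(x)=e^{-N\operatorname{dist}(x,\Gamma)/2}$. All constants may depend on the parameters in Hypothesis \ref{hyp}.

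\section{Preliminaries}\label{sec:prel}

\subsection{The linear operator}
The operator $K$ is self-adjoint on $X$. Its form is the inner product of $H^1$, so it extends to a map $H^1\to(H^1)^*$. Let $A=J^{-1}K$, with domain $H^2$. The next result, proved in Appendix \ref{app:op}, shows that boundary friction damps all high frequencies at the same rate.

\begin{theorem}\label{thm:op}
Let $\kappa=\frac2\pi(\gamma_0^{-1}+\gamma_\pi^{-1})$. There is an isomorphism $\TT$ of $X$, mapping $H^2$ onto $(H^2\cap H^1_0)\times\C^\Gamma$, such that
\[
\TT A\TT^{-1}(z,q)=(-iK_Dz-\kappa z,0)+B(z,q),
\]
where $B$ and $\TT-\Id$ are bounded from $X$ to $X^1$.
\end{theorem}

By bounded perturbation, $A$ generates a strongly continuous group $S(t)$ on $X^\alpha$ for $0\le\alpha<1/2$. Hence \eqref{eq:weak} is equivalent to the mild form of
\begin{equation}\label{eq:mild}
\dd U=\big(AU+J^{-1}g(u)\big)\dd t+\sum_j\gamma_j^{-1}\one_j\,\dd\xi_j .
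\end{equation}
We shall use Theorem \ref{thm:op} as follows. If $\dd U=(AU+F)\dd t+\sum_j\psi_j\dd W_j$, then the first component $z$ of $\TT U$ solves
\begin{equation}\label{eq:z}
\begin{gathered}
\dd z=(-iK_Dz+f)\dd t+\sum_j\zeta_j\dd W_j,\qquad \|u-z\|_{H^1}\lesssim\|U\|_X,\\
\|f\|_{H^\alpha}\lesssim\|U\|_{X^\alpha}+\|F\|_{X^\alpha},\qquad\|\zeta_j\|_{H^\alpha}\lesssim\|\psi_j\|_{X^\alpha}.
\end{gathered}
\end{equation}

\subsection{Dispersive estimates}
The first bound below is a form of Bourgain's $L^4$ estimate \cite{Bo}.

\begin{lemma}\label{lem:disp}
Let $0<\tau\le1$ and $I=(0,\tau)$.
\begin{enumerate}
\item $\|e^{-itK_D}f\|_{L^4(I\times\Dom)}\lesssim\tau^{1/8}\|f\|_2$ and $\|e^{-itK_D}f\|_{L^4(I;C(\overline\Dom))}\lesssim\|f\|_{H^s}$. The same holds for the first component of $S(t)U$, with $\|U\|_X$ and $\|U\|_{X^s}$ on the right.
\item $\|e^{-itK_D}\Pi_{>1/\tau}f\|_{L^\infty(\Dom;L^2(I))}\lesssim\tau^{1/2}\|f\|_2$.
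\item Let $Z(t)=\int_0^te^{-i(t-r)K_D}f\,\dd W_j$, $0<\alpha<1/2$ and $D\ge1/2$. Then $\Ex\|\Pi_{>D}Z(t)\|_{C(\overline\Dom)}^4\lesssim_\alpha(t+D^{-1})^2\|f\|_{H^\alpha}^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the real numbers $\lambda_k$ are $D$-separated, then by \cite{MV}
\begin{equation}\label{eq:MV}
\int_0^\tau\Big|\sum c_ke^{i\lambda_kt}\Big|^2\dd t\lesssim(\tau+D^{-1})\sum|c_k|^2\qquad(\tau>0).
\end{equation}
This gives (2). It also bounds the variance of the increment of $\Pi_{>D}Z(t)$ between $x$ and $x'$ by $C(t+D^{-1})|x-x'|^{2\alpha}\|f\|_{H^\alpha}^2$. This Gaussian field vanishes at $x=0$, so (3) follows from Kolmogorov's criterion.

For (1), write the odd extension of $f$ as $\sum f_ke^{ikx}$. The $m$-th Fourier coefficient of $(e^{-itK_D}f)^2$ has modulus $|\sum_kf_kf_{m-k}e^{-it(m-2k)^2/2}|$. Use Cauchy--Schwarz where $|m-2k|\le\tau^{-1/2}$, and \eqref{eq:MV} on the two remaining ranges. The squared $L^2(I)$ norm is then $\lesssim\tau^{1/2}\sum_k|f_kf_{m-k}|^2$. Summing over $m$ gives the first bound. The second follows from $H^{s,4}\subset C$. Both pass to $S(t)$ by \eqref{eq:z} and Minkowski's inequality.
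\end{proof}

\begin{lemma}\label{lem:stab}
Let $Y=(y,\beta)\in C([0,T];X)$ be a mild solution of $\dot Y=AY+F$ with $F\in L^1_tX$. If $\|F\|_X\le\lambda(\|y\|_4+\|Y\|_X)+f_0$ with $\lambda\ge1$, then
\[
\sup_{t\le T}\|Y\|_X+\|y\|_{L^4_{t,x}}\le C_Te^{C_T\lambda^{8/7}}\big(\|Y(0)\|_X+\|f_0\|_{L^1_t}\big).
\]
\end{lemma}

\begin{proof}
On $[t_0,t_0+\tau]$ let $m=\sup\|Y\|_X+\tau^{-1/8}\|y\|_{L^4_{t,x}}$. Lemma \ref{lem:disp} gives $m\lesssim\|Y(t_0)\|_X+\|f_0\|_{L^1_t}+\lambda\tau^{7/8}m$. Take $\tau=c\lambda^{-8/7}$ and iterate.
\end{proof}

\subsection{An elliptic problem}
Put $\|v\|_{(N)}=\|v\|_X+N^{-1}\|v\|_{H^1}$.

\begin{lemma}\label{lem:ell}
For large $N$, the operator $J+N^{-2}K:H^1\to(H^1)^*$ has an inverse $R_N$, which maps $X$ into $H^2$. For $F\in X$ and $w\in H^1$,
\begin{equation}\label{eq:res}
\|R_N(F+N^{-2}Kw)\|_{(N)}\lesssim\|F\|_X+N^{-1}\|w\|_{H^1}.
\end{equation}
The functions $n_j=-R_N\one_j$ satisfy, for $0\le\alpha<1/2$,
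\begin{equation}\label{eq:layer}
|n_j|+N^{-1}|n_j'|\lesssim\omega_N,\qquad\|\gamma_j^{-1}\one_j-n_j\|_{X^\alpha}\lesssim N^{\alpha-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $(J+N^{-2}K)v=F+N^{-2}Kw$, and call $m$ the right side of \eqref{eq:res}. Testing with $iv$, with $v(j)(1-N|x-j|)_+$ and with $v$ gives, in this order,
\begin{gather*}
\|v\|_2^2\lesssim m\|v\|_{(N)},\qquad|v(j)|\lesssim m+N^{-1/2}\|v\|_{(N)},\\
N^{-2}\|v\|_{H^1}^2\lesssim\sum_j|v(j)|^2+m\|v\|_{(N)}.
\end{gather*}
So $\|v\|_{(N)}\lesssim m$ for large $N$, and the Fredholm alternative gives invertibility.

The function $n_j$ is a combination of $e^{-\lambda x}$ and $e^{-\lambda(\pi-x)}$, where $\lambda^2=1+iN^2$ and $\Re\lambda\ge N/2$. It satisfies $\gamma_kn_j(k)-N^{-2}\partial_nn_j(k)=\delta_{jk}$. The two coefficients are therefore $\gamma_j^{-1}\delta_{jk}+O(N^{-1})$, $k\in\Gamma$. This and interpolation give \eqref{eq:layer}.
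\end{proof}

\subsection{The weak Harris theorem}
For a cost $d$, let $\WW_d(\nu,\nu')$ be the infimum of the mean of $d$ over all couplings of $\nu$ and $\nu'$. We use the following discrete-time form of \cite[Theorem 4.8]{HMS}.

\begin{theorem}\label{thm:harris}
Let $\PP$ be a Markov kernel on a Polish space, and let $V\ge0$ be continuous with $\PP V\le V/8+C_V$. Let $d$ be a continuous symmetric cost with values in $[0,1]$ that vanishes exactly on the diagonal. Suppose that for some $\alpha<1$ we have $\WW_d(\PP(x,\cdot),\PP(y,\cdot))\le\alpha d(x,y)$ whenever $d(x,y)<1$ or $V(x)+V(y)\le10C_V$. Set $\tilde d(x,y)^2=d(x,y)(1+V(x)+V(y))$. Then there are $C,c>0$ such that
\[
\WW_{\tilde d}(\nu\PP^n,\nu'\PP^n)\le Ce^{-cn}\,\WW_{\tilde d}(\nu,\nu')\quad\text{for all }\nu,\nu',n.
\]
\end{theorem}

\section{Well-Posedness}\label{sec:wp}

\subsection{Local solutions}\label{sec:local}
Let $\mathcal Y_T$ be the space of $U\in C([0,T];X^s)$ with $u\in L^4(0,T;C(\overline\Dom))$. By \eqref{eq:z} and Lemma \ref{lem:disp}, the stochastic convolution
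\[
\Psi(t)=\sum_j\sigma_j\gamma_j^{-1}\int_0^tS(t-r)\one_j\,\dd W_j(r)
\]
is a centred Gaussian element of $\mathcal Y_T$, and Duhamel's operator maps $L^1_tX^s$ into $\mathcal Y_T$. The product rule in $H^s\cap L^\infty$ gives
\[
\|g(u)-g(u')\|_{L^1(0,\tau;H^s)}\lesssim\tau^{1/2}\big(\|U\|_{\mathcal Y_\tau}+\|U'\|_{\mathcal Y_\tau}\big)^2\|U-U'\|_{\mathcal Y_\tau}.
\]
A contraction argument for $U-\Psi$ thus gives an adapted local solution, which can be continued in $\mathcal Y$ as long as $\|U\|_{X^s}$ stays bounded. Near a solution on $[0,T]$, the map $(U_0,\Psi)\mapsto U\in\mathcal Y_T$ is Lipschitz. The neighbourhood and the constant depend only on $T$ and on bounds for $U$ and $\Psi$ in $\mathcal Y_T$. Since $H^s\subset L^8$, uniqueness in $C([0,T];X^s)$ follows from Lemma \ref{lem:stab} and
\begin{equation}\label{eq:lipg}
\|g(u)-g(u')\|_2\lesssim(\|u\|_8+\|u'\|_8)^2\|u-u'\|_4 .
\end{equation}

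\subsection{A substitute for the energy}
For $U\in X$ and $N\ge1$ let
\[
\HH_N(U)=\min_{w\in H^1}\big(\HH(w)+N^2\|U-w\|_X^2\big),
\]
and let $w_N$ be the minimizer. The function $\HH_N$ is convex and continuous on $X$. It increases with $N$, and $\HH_{2N}\le4\HH_N$. Given $E\ge1$, put
\[
N_0=E^{1-\delta},\quad\DD=\{2^kN_0:k\ge0\},\quad e_N=E^{\delta^2}N^{1+\delta},\quad a_N=e_N^{1/2}/N .
\]
Then $e_{N_0}=E$, and for $N\ge N_0$
\begin{equation}\label{eq:sizes}
E\le N^{1+2\delta},\qquad N^{-1/2+\delta/2}\le a_N\le N^{-1/2+\delta}.
\end{equation}
We measure the size of a state by $\EE(U)$, where
\[
F_E(U)=\int_{N_0}^\infty\frac{\HH_N(U)}{e_N}\,\frac{\dd N}N,\qquad\EE(U)=\min\{E\ge1:F_E(U)\le1\}.
\]
The monotonicity properties of $\HH_N$ give, for $\lambda\ge1$,
\begin{equation}\label{eq:F}
F_E\asymp\sum_{N\in\DD}\HH_N/e_N,\qquad F_{\lambda E}\le\lambda^{-\delta^2}F_E,\qquad F_{E}\lesssim F_{2E}.
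\end{equation}

\begin{lemma}\label{lem:static}
If $F_E(U)\le M$, then, with constants depending on $M$,
\begin{gather*}
\|U\|_{X^s}\lesssim E^{1/2},\qquad|b|\lesssim E^{1/3},\qquad\|u\|_4\lesssim E^{1/4},\qquad\|u\|_8\lesssim E^{7/24},\\
\|g(u)\|_2\lesssim E^{5/6},\qquad\|\Pi_{>E^{2/5}}u\|_4\lesssim E^{7/30}.
\end{gather*}
The function $\EE$ is continuous on $X^s$ and bounded on bounded sets. Its sublevel sets are compact in $X$.
\end{lemma}

\begin{proof}
Write $U=w+\sum_{N\in\DD}(w_{2N}-w_N)$ with $w=w_{N_0}$. We have $\|w_{2N}-w_N\|_{(N)}\lesssim N^{-1}\HH_N(U)^{1/2}$. Real interpolation between $L^2$ and $H^1$ gives
\[
\|u-w\|_{H^s}^2\lesssim\sum_{N\in\DD}N^{2s-2}\HH_N(U)\lesssim E^{\delta^2}.
\]
In the same way, for $N\in\DD$ and $0\le\alpha\le3/8$,
\begin{equation}\label{eq:tail}
\|U-w_N\|_{X^\alpha}\lesssim N^\alpha a_N\lesssim1 .
\end{equation}
As $H^{3/8}\subset L^8$, it remains to prove the stated bounds for $w$. They follow from $\HH(w)\lesssim E$ and $\|w\|_\infty^3\lesssim\|w\|_4^2\|w\|_{H^1}\lesssim E$, except for the last one. For that, split $w$ into an affine function and an element of $H^1_0$. The Hausdorff--Young inequality gives $\|\Pi_{>D}w\|_4\lesssim E^{1/3}D^{-1/4}+E^{1/2}D^{-3/4}$, and we take $D=E^{2/5}$.

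Now let $U\in X^s$. Let $\ell$ be affine with boundary values $b$, and write $u-\ell=\sum c_k\sin kx$. The competitor $\ell+\Pi_{\le N}(u-\ell)$ gives
\[
\HH_N(U)\lesssim1+\|U\|_{X^s}^4+\sum_k\min(k,N)^2|c_k|^2 .
\]
Hence $F_E$ is bounded on bounded sets of $X^s$. Being convex, it is continuous there. It is lower semicontinuous on $X$ by Fatou's lemma. The assertions on $\EE$ follow from \eqref{eq:F} and the compactness of $X^s\subset X$.
\end{proof}

The minimizers $w_N$ can be replaced by solutions of a linear problem.

\begin{lemma}\label{lem:comp}
Let $F_E(U)\le M$, with $E$ large in terms of $M$. For $N\in\DD$ let $G_N$ be a bulk force with $\|G_N\|_2\le N$, and set $v_N=R_N(JU-N^{-2}G_N)$. Then, with $C$ independent of $M$,
\begin{align}
\HH(v_N)+N^2\|U-v_N\|_X^2&\le C(\HH_N(U)+1),\label{eq:c1}\\
\|U-v_N\|_X&\le C\sum_{L\in\DD,\,L\ge N}\big(L^{-1}\HH(v_L)^{1/2}+L^{-2}\|G_L\|_2\big),\label{eq:c2}\\
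F_E(U)&\le C\sum_{N\in\DD}\HH(v_N)/e_N+C/E.\label{eq:c3}
\end{align}
Moreover, $\|u-v_N\|_{H^\alpha}\lesssim_MN^\alpha a_N$ for $0\le\alpha\le3/8$.
\end{lemma}

\begin{proof}
We have $v_N-w_N=R_N(J(U-w_N)-N^{-2}G_N-N^{-2}Kw_N)$. By \eqref{eq:res}, $N^2\|v_N-w_N\|_{(N)}^2\lesssim\HH_N+1$. Therefore $\|v_N-w_N\|_4^4\lesssim N^{-3}(\HH_N+1)^2\le\HH_N+1$. This proves \eqref{eq:c1} and, with \eqref{eq:tail}, the last assertion. In particular $v_N\to U$ in $X$. Next,
\[
v_N-v_{2N}=N^{-2}R_N\big(-G_N+\tfrac14G_{2N}-\tfrac34Kv_{2N}\big),
\]
so \eqref{eq:res} and telescoping give \eqref{eq:c2}. It follows that
\[
a_N^{-1}\|U-v_N\|_X\lesssim\sum_{L\ge N}(N/L)^s\big((\HH(v_L)+1)/e_L\big)^{1/2}.
\]
Since $\HH_N/e_N\le\HH(v_N)/e_N+a_N^{-2}\|U-v_N\|_X^2$, Young's convolution inequality gives \eqref{eq:c3}.
\end{proof}

\subsection{The filtered equation}\label{sec:filter}
Let $U$ be a local solution and let $N$ be large. Define $G=G_N$, $v=v_N$ and $P=P_N$ by
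\[
N^{-2}\dot G+G=g(u),\quad G(0)=g(u_0),\qquad v=R_N(JU-N^{-2}G),\qquad P=U-v .
\]
The first component of $P$ is $\rho=u-v$. The process $v$ is adapted and continuous in $H^2$. Its definition, together with \eqref{eq:weak} for test functions in $R_N^*X=H^2$, gives
\begin{equation}\label{eq:v}
Kv+G=N^2JP,\qquad\dd v=N^2P\,\dd t+\sum_jn_j\,\dd\xi_j .
\end{equation}
Subtracting this from \eqref{eq:mild}, we get
\begin{equation}\label{eq:P}
\dd P=\big(AP+J^{-1}(g(u)-G)\big)\dd t+\sum_j(\gamma_j^{-1}\one_j-n_j)\,\dd\xi_j .
\end{equation}

The field $v$ solves the nonlinear equation up to the bulk force $Q=G-g(v)$. To compute $Q$, put
\[
\vartheta(t)=\sum_jn_j\int_0^te^{-N^2(t-r)}\dd\xi_j(r),\qquad\tilde v=v-\vartheta,\qquad\tilde\rho=\rho+\vartheta .
\]
By \eqref{eq:v}, $\partial_t\tilde v=N^2\tilde\rho$. Therefore
\[
(N^{-2}\partial_t+1)(G-g(\tilde v))=g(\tilde v+\tilde\rho)-g(\tilde v)-g'(\tilde v)\tilde\rho=:\mathsf r,
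\]
where $g'(u)y=2|u|^2y+u^2\bar y$. With $k_N(t)=N^2e^{-N^2t}$ and convolution on $(0,t)$, we obtain
\begin{equation}\label{eq:Q}
Q=k_N*\mathsf r+e^{-N^2t}Q(0)+\big(g(\tilde v)-g(v)\big),\qquad|\mathsf r|\lesssim(|u|+|\tilde\rho|)|\tilde\rho|^2 .
\end{equation}

Next we turn boundary friction into decay of the energy, using the virial multiplier as in \cite{MZ}.

\begin{lemma}\label{lem:energy}
There are $c,C>0$ and a functional $\LL$ on $H^1$, all independent of $N$, such that $\HH/2\le\LL\le2\HH$ and
\begin{align*}
\dd\LL(v)\le{}&\Big[-c\LL(v)-c|\partial_nv|^2+N^2|\langle Q,\rho\rangle|+C\|Q\|_2\|v\|_{H^1}\Big]\dd t\\
&+C\sum_j\sigma_j^2\big(N+N^{-1/2}\|v\|_4^2\big)\dd t+\sum_j\Re(\overline{\Lambda_j}\,\dd\xi_j).
\end{align*}
The processes $\Lambda_j$ are continuous and adapted, and
\[
|\Lambda_j|\lesssim|\partial_nv|+\|v\|_{H^1}+\|Q\|_2+N^2\int_\Dom|\rho|\,\omega_N\,\dd x .
\]
\end{lemma}

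\begin{proof}
By \eqref{eq:v}, $N^2P=(-i(-v''+v+G),(-\partial_nv(j)/\gamma_j)_j)$. Also $D\HH(v)=Kv+g(v)=N^2JP-Q$. Hence
\[
\langle D\HH(v),N^2P\rangle=-\sum_j\gamma_j^{-1}|\partial_nv(j)|^2-N^2\langle Q,\rho\rangle .
\]
Let $\mathfrak m(v)=\Im\int(x-\frac\pi2)\bar vv'\,\dd x$ and $\mathsf Dv=(2x-\pi)v'+v$. After an integration by parts, $D\mathfrak m(v)$ is the bounded functional on $X$ given by
\[
(y,\beta)\mapsto\Im\int\mathsf Dv\,\bar y\,\dd x+\frac\pi2\sum_j\Im\big(\overline{v(j)}\beta_j\big).
\]
Inserting $N^2P$ and integrating by parts again,
\begin{align*}
D\mathfrak m(v)N^2P={}&2\|v'\|_2^2+\tfrac12\|v\|_4^4+\frac\pi2\sum_j\Big(|v(j)|^2+\tfrac12|v(j)|^4-|\partial_nv(j)|^2\Big)\\
&+O\Big(\sum_j|v(j)||\partial_nv(j)|\Big)+\langle Q,\mathsf Dv\rangle\\
\ge{}&c\HH(v)-C|\partial_nv|^2-C\|Q\|_2\|v\|_{H^1}.
\end{align*}
Take $\LL=\HH-\varepsilon\mathfrak m$ with $\varepsilon$ small. It\^o's formula applies because $v=\tilde v+\vartheta$, where $\tilde v\in C^1_tX^s\cap C_tH^2$ and $\vartheta$ is a semimartingale in a finite-dimensional space of smooth functions. The It\^o correction is $\lesssim\sum_j\sigma_j^2(\|n_j\|_{H^1}^2+\|vn_j\|_2^2)$. The coefficient $\Lambda_j$ is defined by $\Re(\overline{\Lambda_j}\zeta)=D\LL(v)(\zeta n_j)$ for $\zeta\in\C$. Both are estimated by \eqref{eq:layer}.
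\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{prop:main}
There are $T_*,C_*\ge1$ with the following property. For each $T\ge T_*$ there is $E_T$ such that, if $E\ge\max(E_T,\EE(U_0))$, then with probability at least $1-\exp(-E^{2/3+\delta})$ the solution exists on $[0,T]$ and
\[
\sup_{t\le T}\EE(U(t))\le C_*E,\qquad\EE(U(T))\le E/2 .
\]
The same bounds hold for the deterministic equation with $\sigma_j=\mu_j=0$.
\end{proposition}

\begin{proof}
Let $M>1$ be a constant to be fixed in Step 5. Let $t_*$ be the minimum of $T$ and the first time at which $F_E(U(t))=M$. By Lemma \ref{lem:static} the solution exists on $[0,t_*]$. We work on this interval. Implicit constants may depend on $T$ and $M$, but not on $E$ or $N\in\DD$, and $E$ is large. We abbreviate $a=a_N$ and $e=e_N=N^2a^2$.

\emph{Step 1: The good event.} Divide time into intervals $I=[t_I,t_I+\tau)$ of length
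\[
\tau=E^{-2/3-\delta}.
\]
Apply \eqref{eq:z} to \eqref{eq:P}, and let $z,f,\zeta_j$ be the resulting functions. The $\zeta_j$ are deterministic, and $\|\zeta_j\|_{H^\alpha}\lesssim N^{\alpha-1/2}$ by \eqref{eq:layer}. With $c$ from Lemma \ref{lem:energy}, define
\begin{align*}
Z_N(t)&=\sum_j\int_{t_I}^te^{-i(t-r)K_D}\Pi_{>1/\tau}\zeta_j\,\dd W_j\qquad(t\in I),\\
\mathcal M_N(t)&=\sum_j\sigma_j\int_0^{t\wedge t_*}e^{cr}\Re(\overline{\Lambda_j}\,\dd W_j).
\end{align*}
The good event is the event that, for all $N\in\DD$, $j\in\Gamma$ and $t\le T$,
\begin{equation}\label{eq:good}
\begin{gathered}
\Big|\int_0^te^{-N^2(t-r)}\dd W_j\Big|\le a,\qquad\|Z_N\|_{L^4(0,T;L^\infty)}\le a,\\
\mathcal M_N(t)\le N^{-1/10}\big(\langle\mathcal M_N\rangle_t+e\big).
\end{gathered}
\end{equation}
A centred Gaussian vector satisfies $\Pb(\|Z\|>a)\le4\exp(-a^2/(8\Ex\|Z\|^2))$; see \cite[Section 3.1]{LT}. The supremum of the Ornstein--Uhlenbeck process in \eqref{eq:good} has second moment $\lesssim N^{-2}\log N$. Lemma \ref{lem:disp}(3) with $\alpha=\delta/4$ gives $\Ex\|Z_N\|^2\lesssim\tau N^{\delta/2-1}$. For $\mathcal M_N$ we use the exponential martingale inequality. In view of \eqref{eq:sizes}, the good event fails with probability at most
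\[
C\sum_{N\in\DD}\Big(\exp(-c'N^{4/5})+\exp(-c'E^{2/3+\delta}N^{\delta/2})\Big)\le\exp(-E^{2/3+\delta}).
\]
We assume \eqref{eq:good} from now on. In the deterministic case this step is not needed.

\emph{Step 2: Bounds at a fixed time.} Since $G$ is an average of earlier values of $g(u)$, we have $\|G\|_2\lesssim E^{5/6}$, and so $\|G\|_2\le N$. Lemmas \ref{lem:static} and \ref{lem:comp} and \eqref{eq:good} give
\[
\HH(v)\lesssim e,\quad\|P\|_X\lesssim a,\quad\|\rho\|_4\lesssim N^{1/4}a,\quad\|\rho\|_8\lesssim1,\quad|\vartheta|\lesssim a\,\omega_N .
\]
In the last bound, the drift of $\xi_j$ contributes $N^{-2}E^{1/3}\le a$. Thus $u,v,\tilde v,\tilde\rho$ are $O(E^{7/24})$ in $L^8$, and $\|Q(0)\|_2\lesssim E^{7/12}N^{1/4}a$. Put $\mathfrak X=\|\rho\|_{L^4_{t,x}}<\infty$. From \eqref{eq:lipg}, \eqref{eq:Q} and \eqref{eq:z} we get
\begin{equation}\label{eq:force}
\|Q\|_{L^4_tL^2_x}+\|g(u)-G\|_{L^4_tL^2_x}+\|f\|_{L^4_tL^2_x}\lesssim E^{7/12}(\mathfrak X+a).
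\end{equation}
Here the drift of $\xi_j$ contributes $N^{-1/2}|b|\lesssim E^{1/3}a$ to $\|f\|_2$.

\emph{Step 3: Space-time bounds for $\rho$.} For $t\in I$ set
\[
\rho^\sharp(t)=\Pi_{>1/\tau}\Big(e^{-i(t-t_I)K_D}z(t_I)+\int_{t_I}^te^{-i(t-r)K_D}f(r)\,\dd r\Big).
\]
Then $\rho^\flat:=\rho-\rho^\sharp=Z_N+\Pi_{\le1/\tau}\rho+\Pi_{>1/\tau}(\rho-z)$. Testing the first identity in \eqref{eq:v} with sine polynomials gives
\[
\|\Pi_{\le1/\tau}\rho\|_\infty\lesssim\tau^{-1/2}N^{-2}\big(\tau^{-1}e^{1/2}+E^{5/6}\big)\lesssim\tau^{-3/2}N^{-1}a\le E^{3\delta}a .
\]
Since $\|\rho-z\|_{H^1}\lesssim a$, it follows that
\begin{equation}\label{eq:flat}
\|\rho^\flat\|_{L^4_tL^\infty_x}\lesssim E^{3\delta}a .
\end{equation}
Let $m_I=a+\tau^{3/4}\|f\|_{L^4(I;L^2)}$. Lemma \ref{lem:disp} and Minkowski's inequality give
\begin{equation}\label{eq:sharp}
\|\rho^\sharp\|_{L^4(I\times\Dom)}\lesssim\tau^{1/8}m_I,\qquad\|\rho^\sharp\|_{L^\infty(\Dom;L^2(I))}\lesssim\tau^{1/2}m_I .
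\end{equation}
By \eqref{eq:force}, $(\sum_I\tau m_I^4)^{1/4}\lesssim a+\tau E^{7/12}\mathfrak X$. Summing over $I$, we find
\[
\mathfrak X\lesssim\tau^{-1/8}a+\tau^{7/8}E^{7/12}\mathfrak X .
\]
The last term is absorbed, because $\tau^{7/8}E^{7/12}=E^{-7\delta/8}$. We conclude that
\begin{equation}\label{eq:rho}
\begin{gathered}
\|\rho\|_{L^4_{t,x}}+\|\tilde\rho\|_{L^4_{t,x}}+\|\rho^\sharp\|_{L^4_{t,x}}\lesssim\tau^{-1/8}a,\qquad\sum_I\tau m_I^2\lesssim a^2,\\
\|Q\|_{L^4_tL^2_x}\lesssim E^{2/3+\delta}a,\qquad\|\rho\,\omega_N^{1/2}\|_{L^2_{t,x}}\lesssim E^{3\delta}N^{-1/2}a .
\end{gathered}
\end{equation}
The last estimate uses \eqref{eq:flat} and the second bound in \eqref{eq:sharp}.

\emph{Step 4: A bilinear gain.} H\"older's inequality bounds $\|u\tilde\rho\|_{L^2_{t,x}}$ by $CE^{1/4}\tau^{-1/8}a$. We improve this to
\begin{equation}\label{eq:bil}
\|u\tilde\rho\|_{L^2_{t,x}}\lesssim E^{7/30}\tau^{-1/8}a .
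\end{equation}
Let $u^<=\Pi_{\le E^{2/5}}u$. Take in \eqref{eq:weak} a sine polynomial $\varphi$ of degree at most $E^{2/5}$ with $\|\varphi\|_2=1$. The noise term vanishes. Writing $U=w_{N_0}+(U-w_{N_0})$ in $\langle U,K\varphi\rangle$, we get
\[
\|\partial_tu^<\|_2\lesssim E^{2/5}E^{1/2}+E^{4/5}a_{N_0}+E^{5/6}\lesssim E^{9/10}.
\]
Hence $\|u^<\|_{L^2(\Dom;L^\infty(I))}\lesssim E^{1/4}+\tau E^{9/10}\lesssim E^{1/4}$. By \eqref{eq:sharp} and \eqref{eq:rho}, $\|u^<\rho^\sharp\|_{L^2_{t,x}}\lesssim E^{1/4}a$. By Lemma \ref{lem:static} and \eqref{eq:flat}, the remaining parts satisfy
\[
\|(u-u^<)\rho^\sharp\|_{L^2_{t,x}}\lesssim E^{7/30}\tau^{-1/8}a,\qquad\|u(\rho^\flat+\vartheta)\|_{L^2_{t,x}}\lesssim E^{1/4+3\delta}a .
\]
This proves \eqref{eq:bil}.

\emph{Step 5: The energy balance.} We estimate $N^2\int|\langle Q,\rho\rangle|\,\dd t$ using the three terms of \eqref{eq:Q}. By \eqref{eq:rho}, \eqref{eq:bil} and \eqref{eq:sizes}, the first contributes at most
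\begin{align*}
N^2\|\rho\|_{L^4_{t,x}}\|\mathsf r\|_{L^{4/3}_{t,x}}
&\lesssim N^2\|\rho\|_{L^4_{t,x}}\Big(\|u\tilde\rho\|_{L^2_{t,x}}\|\tilde\rho\|_{L^4_{t,x}}+\|\tilde\rho\|_{L^4_{t,x}}^3\Big)\\
&\lesssim e\big(aE^{7/30}\tau^{-3/8}+a^2\tau^{-1/2}\big)\lesssim e\,aE^{29/60+\delta}\le eN^{-1/60+4\delta}.
\end{align*}
The second contributes $\lesssim a\|Q(0)\|_2\lesssim eE^{7/12}N^{-7/4}$. The third contributes
\[
\lesssim N^2aE^{7/12}\|\omega_N^{1/2}\|_4\|\rho\,\omega_N^{1/2}\|_{L^2_{t,x}}\lesssim eE^{7/12+3\delta}N^{-3/4}.
\]
Also $\int\|Q\|_2\|v\|_{H^1}\dd t\lesssim eE^{2/3+\delta}N^{-1}$. Since $\|v\|_4\lesssim E^{1/4}$, the It\^o correction in Lemma \ref{lem:energy} is $\lesssim N$. Each of these five quantities is $\lesssim eN^{-\delta}$.

By \eqref{eq:rho} and Cauchy--Schwarz, for $t\le t_*$,
\[
\int_0^t|\Lambda_j|^2\dd r\lesssim\int_0^t|\partial_nv|^2\dd r+E^{6\delta}e .
\]
Use \eqref{eq:good} for the martingale part of $\xi_j$, and $|\Lambda_j||b_j|\lesssim N^{-1/10}|\Lambda_j|^2+N^{1/10}E^{2/3}$ for its drift. This gives
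\[
\sum_j\int_0^te^{cr}\Re(\overline{\Lambda_j}\,\dd\xi_j)\le CN^{-1/10}\int_0^t|\partial_nv|^2\dd r+Ce_NN^{-\delta}.
\]
The integral on the right is absorbed by the boundary dissipation in Lemma \ref{lem:energy}. Therefore
\[
\HH(v_N(t))\le4e^{-ct}\HH(v_N(0))+C_{T,M}\,e_NN^{-\delta}\qquad(t\le t_*).
\]
Divide by $e_N$ and sum over $\DD$. By \eqref{eq:c1} at time $0$ and \eqref{eq:c3} at time $t$,
\[
F_E(U(t))\le C_1e^{-ct}+C_{T,M}N_0^{-\delta},
\]
where $C_1$ does not depend on $T$ or $M$. Fix $M=C_1+2$. For large $E$ the right side is less than $M$, so $t_*=T$. By \eqref{eq:F}, $\EE(U(t))\le M^{1/\delta^2}E$ on $[0,T]$. Moreover $F_{E/2}(U(T))\le1$ if first $T_*$ and then $E_T$ are large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gwp}]
Letting $E\to\infty$ in Proposition \ref{prop:main} shows that the local solution is almost surely global. The Markov property follows from uniqueness and the continuous dependence established in Section \ref{sec:local}.
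\end{proof}

\section{Exponential Mixing}\label{sec:mix}

Let $p=\frac23+\frac\delta2$ and $V=\exp(\EE^p)$. For a solution on $[0,T]$, with $T\ge T_*$, put
\[
\Xi=\max\Big(C_*^{-1}\sup_{t\le T}\EE(U(t)),\,2\EE(U(T))\Big).
\]
Proposition \ref{prop:main} says that $\Pb(\Xi>E)\le\exp(-E^{2/3+\delta})$ for $E\ge\max(E_T,\EE(U_0))$. Since $2^{-p}<2/3$, we get, for every $\lambda>0$,
\begin{equation}\label{eq:mom}
\Ex\exp(\lambda\Xi^p)\le V(U_0)^\lambda+C_{\lambda,T},\qquad V(U(T))\le\exp(\tfrac23\Xi^p).
\end{equation}
In particular $\PP_{T_*}V\le V/8+C$. Iterating, there is $C_V$ such that
\begin{equation}\label{eq:lyap}
\PP_{nT_*}V\le V/8+C_V\qquad\text{for all }n\ge1 .
\end{equation}
Let $U'$ be a second solution, with driving path $W+\int_0^\cdot\theta\,\dd r$, where $\theta\in L^2(0,T;\C^\Gamma)$. Lemmas \ref{lem:stab} and \ref{lem:static} and \eqref{eq:lipg} give the pathwise bound
\begin{equation}\label{eq:lip}
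\sup_{t\le T}\|U-U'\|_X+\|u-u'\|_{L^4_{t,x}}\le Ce^{C(\Xi+\Xi')^{2/3}}\big(\|U_0-U_0'\|_X+\|\theta\|_{L^2_t}\big).
\end{equation}
Because $p>2/3$, the prefactor has moments of all orders.

\subsection{The linearized equation}
Fix a path $U\in\mathcal Y_T$ and consider, for $Y=(y,\beta)$,
\begin{equation}\label{eq:lin}
\dot Y=AY+\mathsf M(t)Y+\sum_j\sigma_j\gamma_j^{-1}\theta_j\one_j,\qquad\mathsf MY=\big(-ig'(u)y,(-i\mu_j\beta_j)_j\big).
\end{equation}
The norm of $\mathsf M(t)$ on $X$ belongs to $L^2(0,T)$. Hence \eqref{eq:lin} and its adjoint are well posed in $X$, in both directions of time. We write $Y(T)=\JJ Y(0)+\cA\theta$. Along a solution of \eqref{eq:main}, Lemma \ref{lem:stab} bounds $\|\JJ\|+\|\cA\|$ by $C\exp(C\Xi^{2/3})$.

\begin{lemma}\label{lem:ess}
There is an orthogonal projection $\Pi$ of finite rank on $X$ such that $\|\JJ(\Id-\Pi)\|<2e^{-\kappa T}$.
\end{lemma}

\begin{proof}
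It suffices to prove $\limsup\|Y_n(T)\|_X\le e^{-\kappa T}$ when $\theta=0$ and the unit vectors $Y_n(0)$ tend weakly to $0$. In that case $Y_n(t)\rightharpoonup0$ for every $t$. Let $z_n$ be the first component of $\TT Y_n$. The operators $B$ and $\TT-\Id$ are compact on $X$. So $Y_n(t)-(z_n(t),0)\to0$ in $X$ for every $t$, and by dominated convergence
\[
\dot z_n=-iK_Dz_n-\kappa z_n-ig'(u)z_n+f_n,\qquad f_n\to0\text{ in }L^1_tL^2_x .
\]
Consequently,
\[
e^{2\kappa T}\|z_n(T)\|_2^2=\|z_n(0)\|_2^2+2\Im\int_0^T\!\!\int_\Dom e^{2\kappa t}u^2\bar z_n^2\,\dd x\,\dd t+o(1).
\]
We claim that $z_n^2\rightharpoonup0$ in $L^2_{t,x}$, which finishes the proof. This sequence is bounded by Lemma \ref{lem:disp}, so we may test with $\chi(t)\cos mx$, where $\chi\in C_c^1(0,T)$. Write $z_n=\sum_ke^{-i(k^2+1)t}c_{n,k}(t)\sin kx$. The sequences $c_n$ are bounded in $W^{1,1}(0,T;\ell^2)$, and only pairs of modes $k,l$ with $|k-l|\le m$ contribute. An integration by parts in time shows that the pairs with $k+l>D$ contribute $O(D^{-2})$, uniformly in $n$. Each of the finitely many other terms tends to $0$.
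\end{proof}

The next proof is a Carleman argument of a standard kind; compare \cite{BP}.

\begin{lemma}\label{lem:dense}
The range of $\cA$ is dense in $X$.
\end{lemma}

\begin{proof}
\emph{Step 1: The adjoint equation.} Let $Y^*$ solve $\dot Y^*=-(A+\mathsf M)^*Y^*$, with $Y^*(T)$ orthogonal to the range of $\cA$. Since both $\sigma_j$ are positive, duality shows that the boundary components of $Y^*$ vanish on $[0,T]$. So $Y^*=J^*(\phi,0)$ with $\phi\in C_tL^2_x$, and
\[
\frac{\dd}{\dd t}\langle i\phi,\psi\rangle_{L^2}=\langle\phi,-\psi''+\psi\rangle_{L^2}+\langle g'(u)\phi,\psi\rangle_{L^2}\qquad(\psi\in H^2).
\]
No boundary condition is imposed on $\psi$. Hence the extension of $\phi$ by zero solves
\[
(\partial_t-i\partial_x^2)\phi=-i(\phi+g'(u)\phi)\in L^2_{t,x}\quad\text{on }(0,T)\times\R .
\]

\emph{Step 2: Unique continuation.} Let $\chi\in C_c^\infty(0,T)$ equal $1$ near $T/2$. Put $\mathsf p=\lambda((x+1)^2-C_0(t-T/2)^2)$, with $C_0$ so large that $\mathsf p\le0$ on $\operatorname{supp}\chi'\times\overline\Dom$. The operator $e^{\mathsf p}(\partial_t-i\partial_x^2)e^{-\mathsf p}$ is the sum of the symmetric operator $\mathsf S=-\mathsf p_t+2i\mathsf p_x\partial_x+i\mathsf p_{xx}$ and the skew operator $\mathsf A=\partial_t-i\partial_x^2-i\mathsf p_x^2$. Their commutator is
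\[
[\mathsf S,\mathsf A]=-2C_0\lambda-8\lambda\partial_x^2+32\lambda^3(x+1)^2 .
\]
Since $\|(\mathsf S+\mathsf A)w\|^2\ge\langle[\mathsf S,\mathsf A]w,w\rangle$, for large $\lambda$ we have
\[
\lambda^{1/2}\|e^{\mathsf p}f\|_{L^2_tH^1_x}\le\|e^{\mathsf p}(\partial_t-i\partial_x^2)f\|_{L^2_{t,x}}
\]
for all smooth $f$ with compact support in $\{x>-1/2\}$. By mollification this also holds for $f=\chi\phi$. For that choice, the right side is at most
\[
C\big(1+\sup_t\|u\|_4^2\big)\|e^{\mathsf p}f\|_{L^2_tL^\infty_x}+C\|\phi\|_{L^2_{t,x}} .
\]
The first term is absorbed, so $e^{\mathsf p}f$ stays bounded in $L^2_{t,x}$ as $\lambda\to\infty$. Thus $\phi=0$ for $t$ near $T/2$. By uniqueness, $Y^*\equiv0$.
\end{proof}

\subsection{Coupling}
Put $\mathsf V(U,U')=V(U)+V(U')$ and $\mathfrak d(U,U')=\|U-U'\|_X\mathsf V(U,U')$. Fix a multiple $T$ of $T_*$ such that $2e^{-\kappa T}(1+C_V)\le1/8$. The choice of a smooth cylindrical shift in the next proof is as in \cite[Section 3]{LLS}.

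\begin{proposition}\label{prop:coupling}
There are $C_2,\varepsilon_0>0$ with the following property. If $\varepsilon=\|U_0-U_0'\|_X\le\varepsilon_0$, then there are a coupling of the two solutions and an event $\Omega_0$ such that
\[
\Pb(\Omega_0^c)\le C_2\varepsilon,\qquad\Ex\big[1_{\Omega_0}\mathfrak d(U(T),U'(T))\big]\le\tfrac14\mathfrak d(U_0,U_0').
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Large states.} Drive both solutions by the same noise. By \eqref{eq:mom} and \eqref{eq:lip},
\[
\Ex\,\mathfrak d(U(T),U'(T))\le C\varepsilon\,\Ex\exp\big(\tfrac34\max(\Xi,\Xi')^p\big)\le C\varepsilon\,\mathsf V(U_0,U_0')^{3/4}.
\]
This suffices when $\mathsf V(U_0,U_0')\ge R$, for some $R$. The set $\KK=\{V\le R\}$ is compact in $X$. It therefore remains to treat $U_0,U_0'\in\KK$ in a small $X$-neighbourhood of a given $U_0^*\in\KK$.

\emph{Step 2: Choice of the shift.} Let $U^*$ be the solution from $U_0^*$ driven by $W$, and let $\JJ,\cA$ be the corresponding random operators. Let $(\theta^k)$ be a real orthonormal basis of $L^2(0,T;\C^\Gamma)$, and let $(\mathsf g_k)$ be the Gaussian coordinates of $\dot W$ in this basis. By Lemmas \ref{lem:ess} and \ref{lem:dense}, there is almost surely an operator $\Theta$, from $X$ to the span of finitely many $\theta^k$, such that $\|\JJ+\cA\Theta\|<2e^{-\kappa T}$. Indeed, it is enough that $\cA\Theta$ be close to $-\JJ\Pi$.

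We take $\Theta$ to be the first suitable member of a fixed countable dense family, and replace it by $0$ when its index exceeds a large number. Given $\eta>0$, we obtain a random operator with finitely many values such that
\begin{equation}\label{eq:theta}
\big\|(\|\JJ+\cA\Theta\|-2e^{-\kappa T})_+\big\|_{L^2(\Pb)}<\eta .
\end{equation}
Since $\|\cA\|\in L^4(\Pb)$, this inequality survives approximation of $\Theta$ in $L^4(\Pb)$. We may thus assume that $\Theta$ is a $C_c^\infty$ function of $\mathsf g=(\mathsf g_1,\dots,\mathsf g_n)$, with range in $\operatorname{span}(\theta^1,\dots,\theta^n)\cong\R^n$.

For small $\varepsilon$, the map $\mathsf g\mapsto\mathsf g+\Theta(\mathsf g)(U_0'-U_0)$ is a diffeomorphism of $\R^n$. It is $O(\varepsilon)$-close to the identity in $C^1$ and equals the identity outside a fixed compact set. So it changes the Gaussian law by $O(\varepsilon)$ in total variation. Hence there is a Brownian motion $W'$ that equals $W+\int_0^\cdot\Theta(U_0'-U_0)\,\dd r$ on an event $\Omega_0$ with $\Pb(\Omega_0^c)\le C\varepsilon$. We drive $U$ by $W$ and $U'$ by $W'$.

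\emph{Step 3: Linearization.} Let $U_0,U_0'\to U_0^*$ in $X$, within $\KK$. Consider the part of $\Omega_0$ where $\Xi,\Xi',\Xi^*$ are at most a given number. There, \eqref{eq:lip} and interpolation with $H^s$ show that $u$ and $u'$ tend to $u^*$ in $C_tL^8_x$, uniformly. Therefore
\[
\|g(u')-g(u)-g'(u^*)(u'-u)\|_{L^1_tL^2_x}\le o(1)\|u'-u\|_{L^4_{t,x}}=o(\varepsilon).
\]
By Lemma \ref{lem:stab}, $U'(T)-U(T)=(\JJ+\cA\Theta)(U_0'-U_0)+o(\varepsilon)$ on this event. Together with \eqref{eq:mom}, this shows that
\[
\Delta=1_{\Omega_0}\big(\varepsilon^{-1}\|U'(T)-U(T)\|_X-\|\JJ+\cA\Theta\|\big)_+
\]
tends to $0$ in probability. It is bounded in $L^4(\Pb)$ by \eqref{eq:lip}, so it tends to $0$ in $L^2(\Pb)$. With $\mathsf V_T=\mathsf V(U(T),U'(T))$, \eqref{eq:theta} gives
\[
\Ex\big[1_{\Omega_0}\mathfrak d(U(T),U'(T))\big]\le\varepsilon\Big(2e^{-\kappa T}\Ex\mathsf V_T+\big(\eta+\|\Delta\|_{L^2(\Pb)}\big)\|\mathsf V_T\|_{L^2(\Pb)}\Big).
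\]
By \eqref{eq:lyap}, $\Ex\mathsf V_T\le(1+C_V)\mathsf V(U_0,U_0')$. By \eqref{eq:mom}, $\|\mathsf V_T\|_{L^2(\Pb)}$ is bounded in terms of $R$ and $T$. We conclude by taking first $\eta$, and then the neighbourhood, small enough.
\end{proof}

\subsection{Accessibility of the origin}

\begin{lemma}\label{lem:access}
For every $R$ there is $R'$ such that, for each $\varepsilon>0$ and all sufficiently large $t$,
\[
\inf_{V(U_0)\le R}\Pb\big(\|U(t)\|_X\le\varepsilon,\ V(U(t))\le R'\big)>0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The deterministic flow.} Let $U$ solve \eqref{eq:mild} with $\xi=0$ and $V(U_0)\le R$. Iterating Proposition \ref{prop:main}, we find a large $E$, depending only on $R$, such that $F_E(U(t))\le1$ for all $t\ge0$. Constants may now depend on $E$. We use the filters of Section \ref{sec:filter} on $[0,\infty)$, with $\vartheta=0$. Write $\limsup^*$ for $\limsup_{t\to\infty}\sup_{V(U_0)\le R}$. For $N\in\DD$ and a small fixed $\tau$, set
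\[
A_N=\operatorname{lim\,sup}^*\|P_N(t)\|_X,\qquad B_N=\operatorname{lim\,sup}^*\|\rho_N\|_{L^4((t,t+\tau)\times\Dom)} .
\]
By Lemma \ref{lem:comp}, $A_N\lesssim N^{-s}$, $B_N<\infty$, $\|\mathsf r\|_2\lesssim\|\rho\|_4$ and $\|\mathsf r\|_{4/3}\lesssim\|\rho\|_4^2$. Convolution with $k_N$ does not increase the $\limsup^*$ of a norm over $(t,t+\tau)$. So \eqref{eq:P}, \eqref{eq:Q} and Lemma \ref{lem:disp} give $B_N\lesssim\tau^{1/8}A_N+\tau^{7/8}B_N$. Choosing $\tau$ small, independently of $N$, we get $B_N\lesssim A_N$.

Lemma \ref{lem:energy}, \eqref{eq:Q} and \eqref{eq:c2} now yield
\[
\operatorname{lim\,sup}^*\HH(v_N)\lesssim N^2A_N^3+A_N^2,\qquad A_N\lesssim\sum_{L\ge N}\big(A_L^{3/2}+L^{-1}A_L+L^{-2}\big).
\]
The limit may be taken inside the sum because $\HH(v_L)\lesssim L^{2-2s}$. Inserting $A_L\lesssim L^{-s}$ gives $A_N\lesssim N^{-3s/2}$. Hence
\[
\operatorname{lim\,sup}^*\|U(t)\|_X\lesssim A_N+NA_N^{3/2}\lesssim N^{1-9s/4}.
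\]
Since $s>4/9$, letting $N\to\infty$ shows that the left side is $0$.

\emph{Step 2: Adding the noise.} The deterministic solution solves the full equation when $W_j$ is replaced by the path $i\gamma_j\mu_j\sigma_j^{-1}\int_0^\cdot b_j\,\dd r$. For fixed $t$, the Cameron--Martin norm of this path on $[0,t]$ is bounded uniformly in $U_0$. By the Cameron--Martin theorem, $\Psi$ lies in any prescribed $\mathcal Y_t$-ball around the corresponding convolution with probability bounded below. By Section \ref{sec:local}, if the ball is small, the random solution is then within $\min(1,\varepsilon/2)$ of the deterministic one in $X^s$. The deterministic solution is bounded in $X^s$ in terms of $R$ alone, which determines $R'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Let $d=\min(1,\lambda\mathfrak d)$ with $\lambda=\max(1,4C_2,\varepsilon_0^{-1})$. If $d(U_0,U_0')<1$, Proposition \ref{prop:coupling} gives
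\[
\WW_d\big(\PP_T(U_0,\cdot),\PP_T(U_0',\cdot)\big)\le\tfrac12d(U_0,U_0').
\]
In particular $\PP_T$ does not increase $\WW_d$, so the same bound holds for every $\PP_{mT}$. By Lemma \ref{lem:access} there is $m$ such that two independent solutions started in $\{V\le10C_V\}$ satisfy $d\le1/2$ at time $mT$, with probability bounded below. In view of \eqref{eq:lyap}, Theorem \ref{thm:harris} applies to $\PP=\PP_{mT}$ on $X^s$.

Since $\tilde d\ge\min(1,\|U-U'\|_X)$, the measures $\delta_0\PP^n$ form a Cauchy sequence in the bounded Lipschitz metric of $X$. Their limit $\nu$ satisfies $\int V\dd\nu<\infty$, by \eqref{eq:lyap} and lower semicontinuity. By Lemma \ref{lem:static}, $\nu$ is carried by $X^s$ and (1) holds. If $f$ is bounded and Lipschitz on $X$, then by \eqref{eq:lip} the function $\PP f$ is continuous on each compact set $\{V\le R\}\subset X$. Since $V$ has uniformly bounded means, it follows that $\nu\PP=\nu$.

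Theorem \ref{thm:harris} now shows that $\delta_{U_0}\PP^n\to\nu$ for every $U_0\in X^s$. So $\nu$ is the only invariant measure of $\PP$. Each $\nu\PP_r$ is invariant for $\PP$, and hence equals $\nu$. For $t=nmT+r$ with $0\le r<mT$, and $f$ as in (2),
\[
\Big|\PP_tf(U_0)-\int f\,\dd\nu\Big|\le Ce^{-cn}\Big(1+\PP_rV(U_0)+\int V\dd\nu\Big)^{1/2}.
\]
By \eqref{eq:mom}, the last factor is bounded on bounded sets of $X^s$. This proves (2). Part (3) follows from uniqueness and Proposition \ref{prop:gibbs}.
\end{proof}

\appendix

\section{Reduction to the Dirichlet operator}\label{app:op}

\begin{proof}[Proof of Theorem \ref{thm:op}]
\emph{Step 1: The transformation.} Let $D=-\partial_x^2+R$ with $R$ large, and let $D^{-1}$ be its Dirichlet inverse. For $q\in\C^\Gamma$ let $\ell(q)$ solve $D\ell=0$ with boundary values $q$. Let $\mathsf a$ be the affine function with $\mathsf a(0)=1/\gamma_0$ and $\mathsf a(\pi)=-1/\gamma_\pi$, so that $2\mathsf a'=-\kappa$. Define $\TT(u,b)=(z,q)$ by
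\[
Lu=i\mathsf a\,\partial_xD^{-1}u,\qquad q=b-(Lu)|_\Gamma,\qquad z=u-Lu-\ell(q).
\]
The operator $L$ maps $H^k$ to $H^{k+1}$, and its norm on $L^2$ is $O(R^{-1/2})$. So $\TT$ is an isomorphism for large $R$, and $\TT-\Id$ maps $X$ boundedly to $X^1$. Moreover $z\in H^2$ if and only if $u\in H^2$, and in that case $z|_\Gamma=u|_\Gamma-b$. This identifies $\TT H^2$.

\emph{Step 2: The conjugation.} Let $u\in H^2$ and $U=(u,u|_\Gamma)$. Write $(\dot u,\dot b)=AU$ and $(\dot z,\dot q)=\TT AU$. Then $\dot u=-iDu+i(R-1)u$ and $\dot b=(\mathsf au')|_\Gamma$. Since $D^{-1}Du=u-\ell(b)$,
\[
L\dot u=\mathsf au'-\mathsf a\ell(b)'+i(R-1)Lu .
\]
The traces of $\mathsf au'$ cancel in $\dot q$, so $|\dot q|\lesssim\|U\|_X$. Write $\equiv$ for equality up to a linear term whose $H^1$ norm is $\lesssim\|U\|_X$. We have
\[
\dot z\equiv-iDu+i(R-1)u-\mathsf au',\qquad DLu=i\mathsf au'-2i\mathsf a'(D^{-1}u)''\equiv i\mathsf au'+2i\mathsf a'u .
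\]
The second relation gives $-iDz\equiv-iDu-\mathsf au'-2\mathsf a'u$. Since $u\equiv z$, we obtain $\dot z\equiv-iK_Dz+2\mathsf a'z$, as claimed.
\end{proof}

\section{The equilibrium case}\label{app:gibbs}

Assume $\mathsf T_j=\mathsf T$ and $\mu_j=\mu$, and put $\HH^\mu(u)=\HH(u)-\frac\mu2\|u\|_2^2$. Let $\varphi_k$, $k\ge0$, be the functions $\cos kx$ normalized in $L^2$. Let $\nu_0$ be the law of $\sum_k(\mathsf T/(1+k^2))^{1/2}\mathsf z_k\varphi_k$, where the real and imaginary parts of the $\mathsf z_k$ are independent standard Gaussians. The Gibbs measure $\nu_G$ is the law of $(u,u|_\Gamma)$ under the probability measure proportional to
\[
\exp\Big(-\frac1{\mathsf T}\Big(\frac14\|u\|_4^4-\frac\mu2\|u\|_2^2\Big)\Big)\,\nu_0(\dd u).
\]

\begin{proposition}\label{prop:gibbs}
The measure $\nu_G$ is invariant for $(\PP_t)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Galerkin approximations.} Let $\mathcal V_n\subset X$ be the complex span of $\varphi_0,\dots,\varphi_n$, and let $J_n$ be the compression of $J$ to $\mathcal V_n$. It is invertible, because $\langle Jv,iv\rangle=\|v\|_2^2$. Imposing \eqref{eq:weak} on a $\mathcal V_n$-valued process $u_n$, for $\varphi\in\mathcal V_n$, gives
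\[
\dd u_n=\big(J_n^{-1}\nabla\HH^\mu(u_n)-i\mu u_n\big)\dd t-J_n^{-1}\dd B_n .
\]
Here $B_n$ is a Brownian motion with covariance $-\mathsf T(J_n+J_n^*)$. Thus $J_n^{-1}B_n$ has covariance $-\mathsf T(J_n^{-1}+(J_n^{-1})^*)$. The generator is the sum of a reversible Langevin generator and of divergence-free vector fields that preserve $\HH^\mu$. We can therefore take $u_n$ stationary, with density proportional to $e^{-\HH^\mu/\mathsf T}$. These laws converge weakly to $\nu_G$ on $C(\overline\Dom)$, and each of their moments in $C^{1/3}(\overline\Dom)$ is bounded in $n$.

\emph{Step 2: The limit.} The expression $\sum_k2^{-k}(|\langle Jv,\varphi_k\rangle|+|\langle Jv,i\varphi_k\rangle|)$ is a norm on $C(\overline\Dom)$, since a measure on $\overline\Dom$ is determined by its cosine moments. By the equation, the $C^{1/3}_t$ norms of $u_n$ with respect to this norm have bounded moments. By the Aubin--Lions lemma, $(u_n)$ is tight in $L^6(0,T;C(\overline\Dom))$. Along a subsequence, $(u_n,u_n(0),W)$ converges in law to some $(u,u_0,W)$. Here $u_0$ is independent of $W$, and both $u_0$ and $u(t)$, for almost every $t$, have law $\nu_G$.

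For $\varphi\in H^2$ let $\varphi^n$ be its $H^1$-projection onto $\mathcal V_n$. Then $\langle u_n,K\varphi^n\rangle=\langle u_n,K\varphi\rangle$ and $\varphi^n\to\varphi$ in $H^1$. So $(u,u|_\Gamma)$ satisfies \eqref{eq:weak}, and hence the mild equation, for almost every $t$. Both $u$ and the solution of Theorem \ref{thm:gwp} with the same data belong to $L^2_tL^\infty_x$. By Gronwall's lemma in $X$, they coincide. That solution thus has law $\nu_G$ for almost every $t$, and by continuity for every $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} L. Baudouin and J.-P. Puel. Uniqueness and stability in an inverse problem for the Schr\"odinger equation. \emph{Inverse Problems}, 18:1537--1554, 2002.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, and L. Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

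\bibitem{Bo} J. Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. \emph{Geom. Funct. Anal.}, 3:107--156, 1993.

\bibitem{CFL} E. A. Carlen, J. Fr\"ohlich, and J. L. Lebowitz. Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise. \emph{Comm. Math. Phys.}, 342:303--332, 2016.

\bibitem{CCLL} M. M. Cavalcanti, W. J. Corr\^ea, I. Lasiecka, and C. Lefler. Well-posedness and uniform stability for nonlinear Schr\"odinger equations with dynamic/Wentzell boundary conditions. \emph{Indiana Univ. Math. J.}, 65:1445--1502, 2016.

\bibitem{CXZ} Y. Chen, S. Xiang, and Z. Zhang. Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise. arXiv:2604.05911, 2026.

\bibitem{CXZZ} Y. Chen, S. Xiang, Z. Zhang, and J.-C. Zhao. Exponential mixing for the randomly forced NLS equation. arXiv:2506.10318, 2025.

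\bibitem{CLO} K. Cheung, G. Li, and T. Oh. Almost conservation laws for stochastic nonlinear Schr\"odinger equations. \emph{J. Evol. Equ.}, 21:1865--1894, 2021.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao. Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation. \emph{Math. Res. Lett.}, 9:659--682, 2002.

\bibitem{CET} P. Constantin, W. E, and E. S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{DZ} G. Da Prato and J. Zabczyk. Evolution equations with white-noise boundary conditions. \emph{Stochastics Stochastics Rep.}, 42:167--182, 1993.

\bibitem{DO} A. Debussche and C. Odasso. Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation. \emph{J. Evol. Equ.}, 5:317--356, 2005.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, and L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.}, 201:657--697, 1999.

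\bibitem{GT} G. Guadagni and L. E. Thomas. Perturbation theory for a non-equilibrium stationary state of a one-dimensional stochastic wave equation. arXiv:2204.07564, 2022.

\bibitem{HMS} M. Hairer, J. C. Mattingly, and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields}, 149:223--259, 2011.

\bibitem{HLNS} Z. Hani, Y. Li, A. Nahmod, and G. Staffilani. Non-equilibrium steady state for a three-mode energy cascade model. arXiv:2505.16018, 2025.

\bibitem{ILLP} S. Iubini, S. Lepri, R. Livi, and A. Politi. Off-equilibrium Langevin dynamics of the discrete nonlinear Schr\"odinger chain. \emph{J. Stat. Mech.}, P08017, 2013.

\bibitem{LMW} J. L. Lebowitz, Ph. Mounaix, and W.-M. Wang. Approach to equilibrium for the stochastic NLS. \emph{Comm. Math. Phys.}, 321:69--84, 2013.

\bibitem{LRS} J. L. Lebowitz, H. A. Rose, and E. R. Speer. Statistical mechanics of the nonlinear Schr\"odinger equation. \emph{J. Stat. Phys.}, 50:657--687, 1988.

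\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{LL} R. Liu and K. Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459, 2026.

\bibitem{LLS} R. Liu, K. Lu, and L. Shi. Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise. arXiv:2609.08645, 2026.

\bibitem{MZ} E. Machtyngier and E. Zuazua. Stabilization of the Schr\"odinger equation. \emph{Portugal. Math.}, 51:243--256, 1994.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan. Hilbert's inequality. \emph{J. London Math. Soc. (2)}, 8:73--82, 1974.

\bibitem{PTV} F. Planchon, N. Tzvetkov, and N. Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE}, 10:1123--1147, 2017.

\bibitem{RT02} L. Rey-Bellet and L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \emph{Comm. Math. Phys.}, 225:305--329, 2002.

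\bibitem{RT05} L. Rey-Bellet and L. E. Thomas. Low regularity solutions to a gently stochastic nonlinear wave equation in nonequilibrium statistical mechanics. \emph{Stochastic Process. Appl.}, 115:1041--1059, 2005.

\bibitem{Sh} A. Shirikyan. Control and mixing for 2D Navier--Stokes equations with space-time localised noise. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 48:253--280, 2015.

\bibitem{WT} Y. Wang and L. E. Thomas. Stationary state solutions for a gently stochastic nonlinear wave equation with ultraviolet cutoffs. arXiv:1005.1006, 2010.

\end{thebibliography}

\end{document}
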